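\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\Si}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Chollet's conjecture]{Permanents of Hadamard products: Chollet's conjecture and permanental dominance in mean square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
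For $n\times n$ matrices $A=(a_{ij})$ and $B=(b_{ij})$ let $A\circ B=(a_{ij}b_{ij})$. We prove that
$$\per(A\circ B)\le \per(A)\per(B)$$
whenever $A$ and $B$ are Hermitian positive semidefinite. This permanental analog of Oppenheim's inequality was proposed by Chollet in 1982. It follows that the permanent bounds the root mean square of the eigenvalues of the Schur power matrix. It also follows that Lieb's permanental dominance conjecture holds in mean square for every permutation group, and for every character of a group acting on two or more copies of a set. The main tool is a lower bound for permanents of positive semidefinite matrices with one factor for each row, which we compare with a Br\'egman type upper bound.
\end{abstract}

\maketitle

\section{Introduction and Main Results}\label{s1}

Let $A=(a_{ij})$ be a matrix of order $n$. For $\pi\in\Si_n$ put $a_\pi=\prod_i a_{i\pi(i)}$, so that $\per(A)=\sum_\pi a_\pi$. We write $A\ge0$ if $A$ is Hermitian positive semidefinite, and call $A$ a \emph{correlation matrix} if in addition its diagonal entries equal $1$. The submatrix with rows $\cS$ and columns $\cT$ is $A[\cS|\cT]$, we abbreviate $A[\cS|\cS]$ to $A[\cS]$, and $\cS'$ denotes the complement of $\cS$. The empty matrix has permanent $1$.

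If $A\ge0$, the smallest eigenvalue of the \emph{Schur power matrix} $\Pi(A)=(a_{\pi\rho^{-1}})_{\pi,\rho\in\Si_n}$ is $\det(A)$. Soules' permanent-on-top conjecture asserted that the largest one is $\per(A)$. It was in a report on this conjecture \cite{J} that Johnson raised the first of the problems on mixed determinants solved by Borcea and Br\"and\'en \cite{BB}. Those authors later proposed an approach to Soules' conjecture through stable polynomials; see \cite{Sra} for these problems and their negative solution. Soules' conjecture was disproved by Shchesnovich \cite{Sh}, but two of its best known consequences survived.

\begin{conjecture}[Lieb \cite{L}]\label{con1}
If $A\ge0$ and $\chi$ is a character of a subgroup $H$ of $\Si_n$, then $d_\chi(A):=\sum_{\pi\in H}\chi(\pi)a_\pi\le\chi(1)\per(A)$.
\end{conjecture}

\begin{conjecture}[Chollet \cite{C}]\label{con2}
If $A,B\ge0$ have the same order, then $\per(A\circ B)\le\per(A)\per(B)$.
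\end{conjecture}

Conjecture~\ref{con2} is the counterpart of Oppenheim's inequality $\det(A\circ B)\ge\det(A)\det(B)$. It was verified for $n\le3$ in \cite{GH} and for $n=4$ in \cite{Hu,Ro}. A stronger version proposed by Bapat and Sunder was refuted by Drury \cite{D}. For $H=\Si_n$, Conjecture~\ref{con1} has recently been established through order $15$ \cite{Li}. Both conjectures are surveyed in \cite{W,Z}. Our main result is the following.

\begin{theorem}\label{main}
If $A\ge0$, then $\sum_{\pi\in\Si_n}|a_\pi|^2\le\per(A)^2$. Consequently, Conjecture~\ref{con2} holds for every $n$.
\end{theorem}

The second assertion follows from the first by the Cauchy--Schwarz inequality, as Chollet observed. The difficulty is that the left side is a sum of nonnegative terms, while the terms of $\per(A)$ may cancel.

In \S\ref{s2} we bound $\per(A)$ from below by a product over the rows (Theorem~\ref{lower}). In \S\ref{s3} we bound permanents of nonnegative matrices from above by a similar product, and compare the factors. The comparison can fail only for rows in which one off-diagonal entry dominates the others. It uses a small number of numerical evaluations, all of which are specified below. In \S\ref{s4} we show that, in a minimal counterexample, the deficit of such a row is covered by the surplus of the row to which that entry points. This proves Theorem~\ref{main}. Finally, in \S\ref{s5} we derive consequences for Conjecture~\ref{con1}, which we do not prove in general.

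\section{Lower Bounds for Permanents of Correlation Matrices}\label{s2}

In this section $A$ is a correlation matrix of order $n$ and $c_{ij}=|a_{ij}|^2$. Write $a_{ij}=v_i^*v_j$ with unit vectors $v_i\in\mathbb C^n$. Put $\ell_i(z)=v_i^*z$ and $\ell_\cS=\prod_{i\in\cS}\ell_i$. Let $z$ be a standard complex Gaussian vector and give polynomials the inner product $\langle f,g\rangle=\E f(z)\overline{g(z)}$. By Wick's formula,
$$\langle\ell_\cS,\ell_\cT\rangle=\per(A[\cS|\cT]),\qquad |\cS|=|\cT|.$$
The adjoint of multiplication by $\ell_i$ is a directional derivative $\partial_i$ with $\partial_i\ell_i=1$. Hence
\begin{equation}\label{ccr}
\|\ell_ig\|^2=\|g\|^2+\|\partial_ig\|^2.
\end{equation}

We begin with three inequalities of Marcus--Lieb type.

\begin{proposition}\label{fock}
Let $i\ne j$, $P=\per(A)$, $P_i=\per(A[\{i\}'])$ and $P_{ij}=\per(A[\{i,j\}'])$. Then
\begin{itemize}
\item[(a)] $1\le P_{ij}\le P_i\le P$,
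\item[(b)] $|\per(A[\{i\}'|\{j\}'])|^2\le P_i(P-P_i)$,
\item[(c)] $P\ge2c_{ij}P_{ij}+(1-c_{ij})P_i$.
\end{itemize}
\end{proposition}

\begin{proof}
Part (a) follows from \eqref{ccr}. Let $g=\ell_{\{i,j\}'}$. The permanent in (b) is $\langle\ell_jg,\ell_ig\rangle=\langle\partial_i(\ell_jg),g\rangle$. Since $\|\partial_i(\ell_jg)\|^2=P-P_i$ and $\|g\|^2\le P_i$, we get (b).

For (c), choose unitary coordinates in which $\ell_j=z_1$ and $\ell_i=az_1+\sqrt{1-c_{ij}}\,z_2$. Let $f=\ell_i\ell_j$ and $f_k=\partial f/\partial z_k$, and let $T_h$ denote multiplication by $h$. The Leibniz rule gives the well known identity (cf.\ \cite{Re})
$$T_f^*T_f=T_fT_f^*+\sum_kT_{f_k}T_{f_k}^*+\|f\|^2I.$$
Here $\|f\|^2=1+c_{ij}$ and $f_2=\sqrt{1-c_{ij}}\,\ell_j$. Keeping only these two terms yields
$$P=\|fg\|^2\ge(1+c_{ij})P_{ij}+(1-c_{ij})\|\partial_jg\|^2,$$
and $\|\partial_jg\|^2=P_i-P_{ij}$.
\end{proof}

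Applying Jensen's inequality to $\per(A)=\E\prod_i|\ell_i|^2$ loses a constant factor in each row, as in the approximation results of \cite{AGOS,YP}. We cannot afford this loss, since Theorem~\ref{main} is an equality for $A=I$. We therefore first replace $|\ell_i|^2$ by a function without zeros.

\begin{definition}
A continuous function $\varphi:[0,\infty)\to(0,\infty)$ is \emph{admissible} if $\int_0^\infty\varphi(x)e^{-x}dx=1$ and $s\mapsto\log\varphi(e^s)$ is convex with all slopes in $[0,1]$. Put
$$\Psi(\sigma)=\sup_{\varphi\text{ admissible}}\int_0^\infty\log\varphi(\sigma x)\,e^{-x}dx,$$
$$K(y)=y-\log(1+y),\qquad L(y,t)=\Psi(1+y)-\frac{K(y)}{1+t}.$$
\end{definition}

\begin{theorem}\label{lower}
Given $w_1,\ldots,w_n>0$, let $t_i=\sum_{k\ne i}c_{ik}w_k/w_i$ and $y_i=w_i(1+t_i)$. Then
$$\log\per(A)\ge\sum_{i=1}^nL(y_i,t_i).$$
\end{theorem}

\begin{proof}
Let $\varphi_1,\ldots,\varphi_n$ be admissible. We claim that
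\begin{equation}\label{replace}
\per(A)\ge\E\prod_i\varphi_i(|\ell_i|^2).
\end{equation}
Replace the factors $|\ell_i|^2$ one at a time. At step $i$ the product $F$ of the other factors has polynomial growth. It is plurisubharmonic because the logarithm of each factor is. Circular means of subharmonic functions increase with the radius, so $h(x)=\E(F\mid|\ell_i|^2=x)$ is nondecreasing.

The variable $|\ell_i|^2$ has density $e^{-x}$, and $x-\varphi_i(x)$ has mean zero for this density. Since $x/\varphi_i(x)$ is nondecreasing, there is $x_0$ such that $x-\varphi_i(x)$ is nonpositive for $x\le x_0$ and nonnegative for $x\ge x_0$. Thus
$$\int_0^\infty(x-\varphi_i(x))h(x)e^{-x}dx=\int_0^\infty(x-\varphi_i(x))(h(x)-h(x_0))e^{-x}dx\ge0.$$
This proves \eqref{replace}.

Now consider the complex Gaussian measure with covariance $I+\sum_kw_kv_kv_k^*$. Under this measure $|\ell_i|^2$ is exponential with mean $1+y_i$. Its relative entropy with respect to the standard Gaussian is $\tr(X-\log(I+X))$, where $X=(\sqrt{w_iw_k}\,a_{ik})$. Changing measure in \eqref{replace} and applying Jensen's inequality, we get
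$$\log\per(A)\ge\sum_i\Psi(1+y_i)-\tr(X-\log(I+X)).$$
We have $X_{ii}=w_i$ and $(X^2)_{ii}=w_iy_i$. If $\nu_i$ is the spectral measure of $X$ at the $i$-th basis vector, then $x\,d\nu_i(x)/w_i$ is therefore a probability measure with mean $y_i$. The function $\log(1+x)/x=\int_0^1(1+sx)^{-1}ds$ is convex, so
$$(X-\log(I+X))_{ii}\le w_i-w_i\frac{\log(1+y_i)}{y_i}=\frac{K(y_i)}{1+t_i}.\qedhere$$
\end{proof}

Recall the exponential integral
$$E_1(\kappa)=\int_\kappa^\infty\frac{e^{-x}}{x}\,dx=-\gamma-\log\kappa-\sum_{k\ge1}\frac{(-\kappa)^k}{k\cdot k!},$$
where $\gamma$ is Euler's constant.

\begin{lemma}\label{psi}
For $y>0$ put $\sigma=1+y$, $\kappa=1/(y\sigma)$ and $D(y)=ye^{-\kappa}-E_1(\kappa)$. Then for every $\sigma'>0$,
$$\Psi(\sigma')\ge K(y)-D(y)+\Big(y-\frac{y^2e^{-\kappa}}{\sigma}\Big)\log\frac{\sigma'}{\sigma}.$$
Moreover, $D(y)\le e^{-1}(1+2y/3)K(y)^2$.
\end{lemma}

\begin{proof}
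Let $\varphi(x)=\sigma^{-1}e^{xy/\sigma}$ for $x\le1/y$ and $\varphi(x)=\sigma^{-1}e^{1/\sigma}xy$ for $x\ge1/y$. The two ranges contribute $1-e^{-\kappa}$ and $e^{-\kappa}$ to $\int\varphi(x)e^{-x}dx$. The logarithmic slopes are $xy/\sigma<1$ and $1$, respectively. So $\varphi$ is admissible.

The integral $\int\log\varphi(\sigma'x)e^{-x}dx$ is convex in $\log\sigma'$. At $\sigma'=\sigma$ its value and its derivative with respect to $\log\sigma'$ are
$$-\log\sigma+y(1-e^{-\kappa})+E_1(\kappa)\qquad\text{and}\qquad y\big(1-(1+\kappa)e^{-\kappa}\big)+e^{-\kappa}.$$
The tangent line gives the first assertion.

Next, $D(0+)=0$ and
$$D'(y)=e^{-\kappa}y^2/\sigma^2=\kappa e^{-\kappa}y^2K'(y).$$
We have $\kappa e^{-\kappa}\le e^{-1}$, and the inequality $\log(1+y)\le y(6+y)/(6+4y)$ gives $y^2\le(2+4y/3)K(y)$. Integration yields the second assertion.
\end{proof}

We now choose the weights. Put $\omega=5/6$ and
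$$M(t)=\exp\big(2L(\omega(1+t),t)\big).$$

\begin{proposition}\label{weights}
Suppose that every row of $A$ has a nonzero off-diagonal entry. Then there are weights $w_i>0$ and a partition of the indices into \emph{inner} and \emph{outer} ones such that, with $t_i$ as in Theorem~\ref{lower},
\begin{itemize}
\item[(a)] $w_i=\omega$ and $t_i\ge1/3$ if $i$ is inner,
\item[(b)] $w_i\le50/63$, $t_i\le0.35$ and $w_it_i<5/18$ if $i$ is outer,
\item[(c)] $\displaystyle\per(A)^2\ge\prod_{i\text{ outer}}\sqrt{1+t_i^2}\prod_{i\text{ inner}}M(t_i)$.
\end{itemize}
\end{proposition}

\begin{proof}
For $0<y\le15/14$ let $\rho(y)=\min\{8K(y)/7,\,7/27\}$. The two expressions agree at a point $y_*\in(0.83,0.84)$. The functions $y\rho(y)$ and $y(1-\rho(y))$ increase from $0$ to $5/18$ and $50/63$, respectively. Define $\Gamma$ by
$$\Gamma(y\rho(y))=y(1-\rho(y))\quad(0<y<15/14),\qquad\Gamma(u)=\omega\quad(u\ge5/18).$$
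Then $\Gamma$ is nondecreasing and $\Gamma(u)/u\to\infty$ as $u\to0$. For small $\delta>0$ the monotone map
$$w\mapsto\Big(\Gamma\Big(\sum_{k\ne i}c_{ik}w_k\Big)\Big)_{i=1}^n$$
sends $[\delta,\omega]^n$ into itself. By the Knaster--Tarski theorem it has a fixed point $w$. Call $i$ inner if $w_i=\omega$ and outer otherwise. For outer $i$ we have $t_i/(1+t_i)=\rho(y_i)$, and (a) and (b) follow.

By Theorem~\ref{lower}, it remains to show that $2L(y,t)\ge\frac12\log(1+t^2)$ when $t/(1+t)=\rho(y)$. Suppose first that $y\le y_*$. Lemma~\ref{psi} gives
$$2L(y,t)\ge2\rho K-2D\ge(16/7-1.148)K^2\ge0.86\rho^2.$$
The quotient $\frac12\log(1+t^2)/\rho^2$ is the product of $(1+t^2)\log(1+t^2)/(2t^2)$ and $(1+t)^2/(1+t^2)$. Both factors increase on $(0,1]$, and at $t=0.35$ their product is $0.8596\ldots<0.86$. This settles the first case.

If $y\ge y_*$, then $t=0.35$. Lemma~\ref{psi} with $\sigma=2$ gives
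$$L(y,t)\ge0.26+0.6967\log\frac{1+y}{2}-\frac{K(y)}{1.35}\qquad(0.83\le y\le15/14).$$
The right side is concave in $\log(1+y)$ and exceeds $0.03$ at both endpoints, whereas $\frac14\log(1+0.35^2)<0.029$.
\end{proof}

\begin{lemma}\label{lines}
The affine functions $m_k$ in the table below satisfy $m_1\le M$ on $[1/3,2/3]$ and $m_2,\ldots,m_6\le M$ on $[0,\infty)$.
$$\begin{array}{c|c|c|c|l}
k&\sigma_0&M_0&p&m_k(t)\\ \hline
1&2.1&1.04825&0.82159&0.9404+0.337t\\
2&2.45&1.20832&1.01387&0.8999+0.4166t\\
3&2.6&1.28576&1.07581&0.8778+0.4433t\\
4&2.75&1.36780&1.12904&0.853+0.4679t\\
5&3&1.51395&1.20278&0.8057+0.5058t\\
6&3.5&1.83831&1.31170&0.69+0.574t
\end{array}$$
\end{lemma}

\begin{proof}
With $\sigma=e^\lambda=(11+5t)/6$ we have
$$\tfrac12\log M(t)=\Psi(\sigma)-\omega+\omega\lambda/(e^\lambda-1).$$
The last term is convex in $\lambda$. Bound it below by its tangent at $\sigma_0=1+y$ and apply Lemma~\ref{psi} at the same point. This gives $M(t)\ge M_0(\sigma/\sigma_0)^p$, where
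$$\tfrac12\log M_0=K(y)-D(y)-\frac{\omega K(y)}{y},\qquad
\frac p2=y-\frac{y^2e^{-\kappa}}{\sigma_0}+\omega\,\frac{y-\sigma_0\log\sigma_0}{y^2}.$$
The table lists $M_0$ and $p$ to five decimals. For $k\ge2$ we have $p>1$, so the minorant lies above its tangent line at $\sigma_0$. The function $m_k$ is this line with its coefficients rounded down. For $k=1$ the minorant is concave. It exceeds $1.0528$ at $t=1/3$ and $1.1653$ at $t=2/3$, so it lies above $m_1$ between these points.
\end{proof}

\section{Br\'egman Type Upper Bounds and a Comparison of Rows}\label{s3}

The next proposition combines Radhakrishnan's proof \cite{Ra} of Br\'egman's theorem \cite{Br}, in the weighted form used by Anari and Rezaei \cite{AR}, with Soules' use of multilinearity \cite{So}.

\begin{definition}
Let $x\ne0$ be a nonnegative vector. For positive weights $p_j$ on its support, put
$$\log N_p(x)=\max_{j:\,x_j>0}\Big(\log\frac{x_j}{p_j}+\E\log\sum_{k\succeq j}p_k\Big),$$
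where $\succeq$ is a uniformly random linear order of the support. Let $N(x)$ be the infimum of $\sum_rN_{p^{(r)}}(x^{(r)})$ over all finite decompositions $x=\sum_rx^{(r)}$ into nonzero nonnegative vectors and all choices of weights.
\end{definition}

The function $N$ is homogeneous, convex and symmetric, and it ignores zero coordinates. In particular $N(x)\le N(x')$ whenever $x$ is majorized by $x'$.

\begin{proposition}\label{upper}
If a nonnegative square matrix $B$ has nonzero rows $x^1,\ldots,x^n$, then $\per(B)\le\prod_iN(x^i)$.
\end{proposition}

\begin{proof}
By multilinearity it suffices to show that $\per(B)\le\prod_iN_{p^i}(x^i)$ for arbitrary weights $p^i$, extended by zero off the supports. We may assume that $\per(B)>0$.

Fix an order of the rows. Let each row $i$ in turn choose an unused column $j$ with probability proportional to $p^i_j$, stopping if this is impossible. Let $q(\pi)$ be the probability of producing $\pi$. If $\pi$ is drawn with probability $b_\pi/\per(B)$, the nonnegativity of relative entropy gives
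$$\log\per(B)\le\E\log\frac{b_\pi}{q(\pi)}
=\sum_i\E\Big(\log\frac{b_{i\pi(i)}}{p^i_{\pi(i)}}+\log\sum_{k\succeq\pi(i)}p^i_k\Big),$$
where $\succeq$ is the image under $\pi$ of the order of the rows. Now average over all orders of the rows. For each fixed $\pi$ the order $\succeq$ is then uniform, and the $i$-th term is at most $\log N_{p^i}(x^i)$.
\end{proof}

Equal weights give $N(1,\ldots,1)\le(k!)^{1/k}$ for $k$ ones. The weights $(1,b^2)$ give
\begin{equation}\label{two}
N(1,b)\le\sqrt{1+b^2}.
\end{equation}
For three coordinates we have
$$N_p(x)^6=(p_1+p_2+p_3)^2\max_j\Big(x_j^6p_j^{-4}\prod_{k\ne j}(p_j+p_k)\Big).$$
Substitution yields the following bounds.
\begin{equation}\label{anchors}
\begin{array}{l|l|l}
x&p&N(x)\le\\ \hline
(1,1/4,1/12)&(1,\,0.066,\,0.0126)&1.0387\\
(1,1/2,1/6)&(1,\,0.2605,\,0.048)&1.1458\\
(1,3/4,1/4)&(1,\,0.575,\,0.1013)&1.3022\\
(1,1,1/3)&(1,\,1,\,0.1683)&1.4910\\
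(1,1,1/2)&(1,\,1,\,0.3186)&1.5558\\
(1,1,1)&(1,\,1,\,1)&1.8172\\
(1,1,1,1/2)&(1,\,1,\,1,\,0.355)&1.97
\end{array}
\end{equation}
In the last line the two values in the maximum defining $\log N_p$ are $0.6777\ldots$ and $0.6762\ldots$.

Define the nondecreasing functions
$$\theta_1(t)=0.0105+0.13(t-2),\qquad\theta_2(t)=0.011+0.028(t-2),$$
$$\theta(t)=\min\{0.075,\max\{\theta_1(t),\theta_2(t)\}\}.$$
Note that $\theta(t)>0$ implies $t>3/2$.

\begin{proposition}\label{rows}
Let $x$ be a vector with entries in $[0,1]$ and sum $t\ge1/3$, and put $s=\log(M(t)/N(1,x))$.
\begin{itemize}
\item[(a)] If $t\ge3/2$, then $s\ge\max\{0,\theta(t)\}$.
\item[(b)] Suppose that $s<0$. Let $b$ be the largest entry of $x$, $u=t-b$ and $\eps=u/b$. Then $b>0.32$, $\eps\le0.45$ and
$$-s\le\frac{b^2}{1+u}\,\theta(T),\qquad\text{where } T=b+1.75-2.1\eps.$$
\end{itemize}
\end{proposition}

\begin{proof}
(a) The vector $x$ is majorized by $(1,\ldots,1,t-\lfloor t\rfloor)$. Let $F$ be the piecewise linear function with values $1.5558$, $1.8172$, $1.97$ at $t=3/2$, $2$, $5/2$, and with $F(t)=0.72+t/2$ for $t\ge5/2$. Since $(k!)^{1/k}\le0.22+k/2$ for $k\ge4$, convexity and \eqref{anchors} give $N(1,x)\le F(t)$.

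On $[3/2,2]$ we have $F\le m_5$, so $s\ge0$. If moreover $\theta_2(t)>0$, then
$$s\ge\frac{m_6(t)-F(t)}{m_6(t)}\ge\frac{0.0208+0.0512(t-2)}{1.838}\ge\theta_2(t).$$
As $\theta_1\le\theta_2$ on this interval, (a) holds there. On $[2,5/2]$ the function $\log(m_6/F)$ is concave. It exceeds $0.0113$ and $0.0757$ at the respective endpoints, so it dominates both $\theta_1$ and $\theta_2$. For $t\ge5/2$ it is increasing. This proves (a).

(b) By (a) we have $t<3/2$. We distinguish two cases.

\smallskip
\emph{Case 1: $\eps\le1/3$.} Then $1/4\le b\le1$. Let $g$ be the piecewise linear function whose values at $1/4$, $1/2$, $3/4$, $1$ are the first four bounds in \eqref{anchors}. Thus $N(1,b,b/3)\le g(b)$. Choose $m$ according to the table below. We claim that
\begin{align}
\sqrt{1+b^2}-m(b)&\le b^2(0.13b-0.022)&&(1/3\le b\le1),\label{i1}\\
g(b)-m(4b/3)&\le b^2(0.13b-0.113)&&(1/4\le b\le1),\label{i2}\\
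\sqrt{1+b^2}-m(b)&\le0.075\,b^2m(b)&&(1/3\le b\le1).\label{i3}
\end{align}
Evaluate the right side minus the left side at $b=1/3$ and at the multiples of $0.05$ in the stated range. On each interval these values are at least the following multiples of $10^{-4}$.
$$\begin{array}{c|c|c|c|c}
b&m&\eqref{i1}&\eqref{i2}&\eqref{i3}\\ \hline
{[0.25,0.5]}&m_1&9&70&70\\
{[0.5,0.75]}&m_2&9&55&100\\
{[0.75,0.85]}&m_3&27&6&100\\
{[0.85,1]}&m_4&22&19&57
\end{array}$$
On each interval all three differences have second derivative at most $1$. They therefore fall below their linear interpolants by at most $0.05^2/8<4\cdot10^{-4}$. This proves the claim.

Put $\delta=N(1,b,u)-m(t)$. By majorization and Lemma~\ref{lines},
\begin{equation}\label{deficit}
0<-s\le\delta/m(t).
\end{equation}
For fixed $b$, the quantity $\delta$ is convex in $u$, while
$$b^2\theta_1(T)=b^2(0.13b-0.022)-0.273bu$$
is affine in $u$. If $b\ge1/3$, then \eqref{two}, \eqref{i1} and \eqref{i2} compare the two at $u=0$ and $u=b/3$. Hence
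\begin{equation}\label{delta}
\delta\le b^2\theta_1(T).
\end{equation}
If $b=1/3-d$ with $d>0$, then $d\le u\le b/3$. At $u=d$, interpolation between $(1,1/3,0)$ and $(1,1/4,1/12)$ gives
$$\delta\le0.0014-0.18d\le0.0023-0.12d\le b^2\theta_1(T).$$
Together with \eqref{i2}, this proves \eqref{delta} again. If $b\le0.32$, then $\delta<0$ at both ends of the range of $u$, contrary to \eqref{deficit}. Thus $b>0.32$.

Next we show that $m(t)\ge1+u$. For $m=m_2,m_3,m_4$ it is enough to check this at $u=b/3$, where it is immediate. For $m=m_1$, the positivity of $\theta_1(T)$ forces $\eps<1/6$. Then $u<t/7$, and $m_1(t)\ge1+t/7$ because $t\ge1/3$. So \eqref{deficit} and \eqref{delta} give
$$-(1+u)s\le b^2\theta_1(T).$$
It remains to show that $-(1+u)s\le0.075b^2$. For $b\le1/3$ this holds because $\theta_1(T)\le0.075$. For $b\ge1/3$, convexity, \eqref{i2} and \eqref{i3} give
$$\delta\le(1-3\eps)\,0.075b^2m(b)+3\eps\cdot0.017b^2\le0.075b^2m(t)(1-2\eps),$$
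and $(1+u)(1-2\eps)\le1$.

\smallskip
\emph{Case 2: $\eps>1/3$.} If $t\le1$, then $x$ is majorized by $(3t/4,t/4)$, and \eqref{i2} at $3t/4$ gives $s\ge0$. Hence $1<t<3/2$. Put $\delta=N(1,b,u)-m_5(b+u)$, a convex function of $(b,u)$. At the points
$$(3/4,1/4),\qquad(1,1/3),\qquad(1,1/2)$$
it is at most $-0.0093$, $0.0109$ and $-0.0086$, respectively. If $b\le t/2+1/4$, then $x$ is majorized by a point of the segment joining the first and third points, and again $s\ge0$. So $(b,u)$ lies in the triangle spanned by the three points. On this triangle $m_5(t)\ge1+u$. Writing $b=1-d$ and $\eps=1/3+\eta$, we get
$$0<-(1+u)s\le\delta\le0.0109-0.0808d-0.117b\eta.$$
It follows that $b>0.86$ and $\eta<0.11$, so $\eps<0.45$. Finally, $\theta_2(T)=0.0124-0.028d-0.0588\eta\le0.0124$, and therefore
$$b^2\theta(T)\ge b^2\theta_2(T)\ge0.0124-0.0528d-0.0588\eta\ge\delta.\qedhere$$
\end{proof}

\section{Proof of Conjecture~\ref{con2}}\label{s4}

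If $A\ge0$ has a zero diagonal entry, then both sides in Theorem~\ref{main} vanish. The two sides also scale in the same way under positive diagonal congruences. So it suffices to treat correlation matrices.

Throughout this section we suppose that $A$ is a correlation matrix of least order for which the theorem fails. The matrix $C=(c_{ij})=A\circ\overline A$ is again a correlation matrix, by Schur's product theorem. Put $Q(\cS)=\per(C[\cS])$. Then
\begin{equation}\label{minimal}
\per(C)>\per(A)^2,\qquad Q(\cS)\le\per(A[\cS])^2\quad\text{for every proper subset }\cS.
\end{equation}
Every row of $A$ has a nonzero off-diagonal entry, since otherwise its index could be deleted. Fix weights as in Proposition~\ref{weights}. For an inner index $i$ let
$$o_i=\sum_{k\text{ outer}}c_{ik}w_k/\omega$$
be the contribution of the outer indices to $t_i$. For $k,l\in\cU$ write
$$Q(\cU;k,l)=\per(C[\cU\setminus\{l\}|\cU\setminus\{k\}]).$$

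\begin{lemma}\label{expand}
Let $i\notin\cU$ be inner. There are numbers $\alpha\ge0$ and $\delta_k\ge0$, for inner $k\in\cU$, such that $\alpha+\sum_k\delta_k\le0.35\,o_i$ and
$$Q(\cU\cup\{i\})\le(1+\alpha)Q(\cU)+\sum_{k,l\in\cU\text{ inner}}(c_{ik}+\delta_k)(c_{il}+\delta_l)\,Q(\cU;k,l).$$
\end{lemma}

\begin{proof}
Consider walks with distinct consecutive indices, all of whose intermediate indices are outer. The weight of a walk is the product of the entries of $C$ along it.

Let $r$ be outer. The walks from $r$ to inner indices have total weight at most $t_rw_r/\omega$. Indeed, this follows by induction on the maximal length allowed, since every outer $k$ has $t_k\le1$ and $\sum_{k\ne r}c_{rk}w_k/\omega=t_rw_r/\omega$. Let $\alpha$ and $\delta_k$ be the total weights of the walks of length at least two from $i$ to $i$ and from $i$ to $k$, respectively. The first assertion follows from $t_r\le0.35$.

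Now take a permutation of $\cU\cup\{i\}$. If $i$ is the only inner index in its cycle, remove that cycle and make its outer indices fixed points. Such permutations contribute at most $(1+\alpha)Q(\cU)$. Otherwise, let $k$ be the first inner index after $i$ in the cycle and $l$ the last one before $i$. Remove the walks from $i$ to $k$ and from $l$ to $i$, and make their intermediate indices fixed points. What remains is a term of $Q(\cU;k,l)$. This term and the two walks determine the permutation. Since $C$ is symmetric, the bound follows.
\end{proof}

\begin{proposition}\label{hub}
Let $i\ne j$ be inner indices with $b=c_{ij}>0$, and suppose that $\eps=(t_i-b)/b\le0.45$. Then $t_j>b+1.75-2.1\eps$.
\end{proposition}

\begin{proof}
Suppose that $t_j-b\le Y:=1.75-2.1\eps$. Define $\mu\ge1$ and $\xi\ge0$ by
$$\mu^2=1+\xi^2=\frac{Q(\{i\}')}{Q(\{i,j\}')},$$
and put $\xi_0=1.41-1.125\eps\in[0.9,1.41]$.

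We first show that $\xi\le\xi_0$. Apply Lemma~\ref{expand} to the index $j$ and $\cU=\{i,j\}'$. Let $c=(c_{jk})$, $\delta=(\delta_k)$ and $R=(Q(\cU;k,l)/Q(\cU))$, all indexed by the inner elements of $\cU$. Then
$$\xi^2\le\alpha+(c+\delta)^TR(c+\delta).$$
Put $q_k=R_{kk}$. Proposition~\ref{fock}, applied to $C[\cU]$, gives $q_k\le1$ and
$$R_{kl}\le\sqrt{q_k(1-q_k)}\le1/2\qquad(k\ne l).$$
Let $v=\sum_kc_k$, so that $v+o_j=t_j-b\le1.75$. Maximizing over each $q_k$, we get
$$c^TRc\le\sum_kc_k\Big(c_kq_k+(v-c_k)\sqrt{q_k(1-q_k)}\Big)\le\sum_kc_k\,\frac{c_k+\sqrt{c_k^2+(v-c_k)^2}}{2}.$$
If $v\le1$, the last fraction is at most $1$. If $1\le v\le1.75$, its convexity in $c_k\in[0,1]$ bounds it by $(1+\sqrt{1+(v-1)^2})/2\le(v+5)/6$. Hence
$$c^TRc\le G(v):=\max\{v,\ v(v+5)/6\}.$$
Every entry of $Rc$ is at most $(1+v)/2$. With $|\delta|=\sum_k\delta_k$, we therefore have
$$\alpha+2\delta^TRc+\delta^TR\delta\le(\alpha+|\delta|)(1+v+|\delta|)\le0.35\,o_j\cdot2.75\le o_j.$$
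The slopes of $G$ are at least $1$, so $\xi^2\le G(v+o_j)\le G(Y)$. Now $\sqrt Y\le(1+Y)/2\le\xi_0$, and
$$\xi_0^2-Y(Y+5)/6=0.01935-0.1975\eps+0.530625\eps^2>0$$
because the discriminant is negative. Thus $\xi\le\xi_0$. In particular $1\le\mu\le2$.

Since $\eps\xi_0^2\le0.37$ for $0\le\eps\le0.45$, we also have
$$(\xi_0+\eps)^2+\eps^2\xi_0^2\le1.9881+0.0175\eps+0.015625\eps^2<2.$$
Consequently,
\begin{equation}\label{budget}
(1+\eps\xi_0)^2+\eps^2\le3-\xi_0^2\le4-\mu^2.
\end{equation}

Next apply Lemma~\ref{expand} to the index $i$ and $\cU=\{i\}'$. From now on $\alpha$ and $\delta_k$ refer to this application. Put $Q_0=Q(\{i,j\}')=Q(\cU;j,j)$. Proposition~\ref{fock} gives $Q(\cU;j,k)\le\xi Q_0$ and $Q(\cU;k,l)\le\mu^2Q_0$ for $k,l\ne j$. Define
$$h=\frac1b\sum_{k\ne i,j\text{ inner}}(c_{ik}+\delta_k),\qquad Z=1+\frac{\delta_j}{b}+h\xi_0.$$
Since $\mu^2\le1+\xi_0^2\le3$, we obtain
\begin{equation}\label{step}
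\per(C)/Q_0\le\mu^2+3\alpha+b^2(Z^2+h^2).
\end{equation}
Recall that $\alpha+\sum_k\delta_k\le0.35\,o_i$ and $\eps b=o_i+\sum_{k\ne i,j\text{ inner}}c_{ik}$. As $1.5\cdot0.35\le\xi_0\le1.5$, it follows that
$$h\le\eps,\qquad Z+1.5\alpha/b\le1+\eps\xi_0.$$
Using $Z\ge1$ and \eqref{budget}, we get $3\alpha/b+Z^2+h^2\le4-\mu^2$. Since $b\le1$ and $(2-\mu)^2\le1\le Z^2$, inequality \eqref{step} now gives
\begin{align*}
\per(C)/Q_0&\le\mu^2+b^2(2-\mu)^2+b\big(3\alpha/b+Z^2+h^2-(2-\mu)^2\big)\\
&\le\mu^2+b^2(2-\mu)^2+2b\mu(2-\mu)=\big(2b+(1-b)\mu\big)^2.
\end{align*}
On the other hand, Proposition~\ref{fock}(c) and the minimality of $A$ give
$$\per(A)\ge2b\sqrt{Q_0}+(1-b)\sqrt{Q(\{i\}')}=\big(2b+(1-b)\mu\big)\sqrt{Q_0}.$$
Thus $\per(C)\le\per(A)^2$, contrary to \eqref{minimal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The matrix $B=(c_{ik}w_k/w_i)$ has the same permanent as $C$. Its $i$-th row $x^i$ has diagonal entry $1$ and off-diagonal sum $t_i$. By majorization and \eqref{two}, $N(x^i)\le\sqrt{1+t_i^2}$ for every $i$. For inner $i$ put $s_i=\log(M(t_i)/N(x^i))$. Propositions~\ref{weights} and~\ref{upper} give
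\begin{equation}\label{total}
\log\frac{\per(A)^2}{\per(C)}\ge\sum_{i\text{ inner}}s_i.
\end{equation}
We show that the right side is nonnegative.

The entries of an inner row of $B$ lie in $[0,1]$, so Proposition~\ref{rows} applies to it. For each inner $i$ with $s_i<0$, choose an index $j=j(i)$ at which the largest off-diagonal entry of $x^i$ occurs. This entry exceeds $0.32$. If $j$ were outer, then $c_{ij}\omega\le w_jt_j<5/18$, and the entry would be
$$c_{ij}\frac{w_j}{\omega}<\frac13\cdot\frac{20}{21}<0.32.$$
So $j$ is inner and the entry equals $c_{ij}$. Put $u_i=t_i-c_{ij}$. Propositions~\ref{rows}(b) and~\ref{hub} give
$$0<-s_i\le\frac{c_{ij}^2}{1+u_i}\,\theta(t_j).$$
In particular $\theta(t_j)>0$. Hence $t_j>3/2$, and $s_j\ge\theta(t_j)>0$ by Proposition~\ref{rows}(a).

Fix such an index $j$, and let $\cS$ be the set of all inner $i$ with $s_i<0$ and $j(i)=j$. For $i\in\cS$ we have $\sum_{k\in\cS}c_{ik}\le1+u_i$. We conclude with Selberg's form of Bessel's inequality. Put $\lambda_i=c_{ij}/(1+u_i)$. Since $C\ge0$ and $2\lambda_i\lambda_k\le\lambda_i^2+\lambda_k^2$,
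$$0\le1-2\sum_{i\in\cS}\lambda_ic_{ij}+\sum_{i,k\in\cS}\lambda_i\lambda_kc_{ik}\le1-\sum_{i\in\cS}\frac{c_{ij}^2}{1+u_i}.$$
Therefore $s_j+\sum_{i\in\cS}s_i\ge0$. Every negative term in \eqref{total} belongs to exactly one such group. So $\per(C)\le\per(A)^2$, which contradicts \eqref{minimal} and proves the first assertion.

Finally, for arbitrary $A,B\ge0$ of order $n$,
$$\per(A\circ B)\le\sum_\pi|a_\pi b_\pi|\le\Big(\sum_\pi|a_\pi|^2\Big)^{1/2}\Big(\sum_\pi|b_\pi|^2\Big)^{1/2}\le\per(A)\per(B).\qedhere$$
\end{proof}

\section{Applications to Permanental Dominance and a Problem}\label{s5}

Although the largest eigenvalue of $\Pi(A)$ can exceed $\per(A)$, the quadratic mean of its eigenvalues cannot. Likewise, Conjecture~\ref{con1} holds in mean square with respect to the Plancherel measure.

\begin{corollary}\label{meansq}
Let $A\ge0$ have order $n$. Then
\begin{itemize}
\item[(a)] the eigenvalues $\lambda_1,\ldots,\lambda_{n!}$ of $\Pi(A)$ satisfy $\frac1{n!}\sum_k\lambda_k^2\le\per(A)^2$,
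\item[(b)] for every subgroup $H$ of $\Si_n$,
$$\sum_{\chi\in\operatorname{Irr}(H)}\frac{\chi(1)^2}{|H|}\Big(\frac{d_\chi(A)}{\chi(1)}\Big)^2\le\per(A)^2.$$
\end{itemize}
\end{corollary}

\begin{proof}
The left side in (a) equals $\sum_\pi|a_\pi|^2$. By orthogonality of characters, the left side in (b) equals $\sum_{\mathcal K}|\mathcal K|^{-1}|\sum_{\pi\in\mathcal K}a_\pi|^2$, where $\mathcal K$ runs over the conjugacy classes of $H$. This is at most $\sum_{\pi\in H}|a_\pi|^2$. Now apply Theorem~\ref{main}.
\end{proof}

\begin{corollary}\label{copies}
Let $k\ge2$, and let a subgroup $H$ of $\Si_n$ act diagonally on $k$ disjoint copies of $\{1,\ldots,n\}$. Then every $A\ge0$ of order $kn$ satisfies $\sum_{\pi\in H}|a_\pi|\le\per(A)$. In particular, Conjecture~\ref{con1} holds for every character of this subgroup of $\Si_{kn}$.
\end{corollary}

\begin{proof}
Let $A_1,\ldots,A_k$ be the diagonal blocks of $A$. Each $a_\pi$ is a product of one term from each $\per(A_r)$. A term of $\per(A_r)$ has modulus at most the product of the diagonal entries of $A_r$, hence at most $\per(A_r)$ by Proposition~\ref{fock}(a). Use this for $r\ge3$, and use Theorem~\ref{main} with the Cauchy--Schwarz inequality for $r=1,2$. This gives $\sum_{\pi\in H}|a_\pi|\le\prod_r\per(A_r)$. By Lieb's permanental analog of Fischer's inequality \cite{L}, the last product is at most $\per(A)$.
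\end{proof}

Conjecture~\ref{con2} is also the case of Marcus' permanent-of-permanents conjecture (see \cite{W,Z}) in which all blocks are diagonal $2\times2$ matrices. The general case would seem to require the following extension of \S\ref{s2}.

\begin{problem}
Let $A=(A_{IJ})\ge0$ be partitioned into square blocks of equal order, with $\per(A_{II})>0$. Is there an analog of Theorem~\ref{lower} for $\per(A)/\prod_I\per(A_{II})$ which is strong enough to prove Marcus' inequality $\per\big((\per A_{IJ})_{I,J}\big)\le\per(A)$?
\end{problem}

\end{document}
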